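\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{fthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{frem}[fthm]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\sT}{\mathsf T}
\newcommand{\sP}{\mathsf P}
\newcommand{\tH}{\widetilde H}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}
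\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}

\title{Symmetric functions and Hilbert schemes\\ of plane curve singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Summing the characters of Springer representations over the ideals of a plane curve singularity gives a symmetric function with two parameters. We prove that blowing down acts on this function by the operator $\nabla$ of Macdonald theory, and we deduce a formula for it in the elliptic Hall algebra. The formula identifies the point counts, and the weight polynomials, of the Hilbert schemes of every reduced plane curve singularity with the DAHA superpolynomial of its link, as Cherednik conjectured. The proof is valid in every characteristic, including mixed characteristic.
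\end{abstract}

\section*{Introduction}

Let $\Bbbk$ be a field with $Q$ elements. A nilpotent operator on $V=\Bbbk^n$ determines a symmetric function $\ch V$, whose coefficients count the stable flags in $V$. It is the graded character of a total Springer representation, evaluated at $Q$. Kato \cite{Kat} places these representations inside a categorification of the ring $\La$ of symmetric functions, where they correspond to the Hall--Littlewood basis. In affine Springer theory, $V$ is replaced by a torsion-free module over a plane curve singularity, and one expects Macdonald's two-parameter theory to replace that of Hall and Littlewood. We prove this at the level of characters.

Let $(\cO,\mathfrak m)$ be a complete regular local ring of dimension two with residue field $\Bbbk$, and let $\mathfrak m=(x,y)$. Let $C=\Spec R$ be a reduced curve in $\Spec\cO$ that has finite intersection number $n$ with $\{x=0\}$, and let $\delta$ be its delta invariant. We put
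$$\bZ_C:=\sum_{I\subset R}q^{\,\mathrm{length}\,R/I}\ch(I/xI),\qquad \Phi_C:=t^{\delta}\,\omega\bZ_C,\qquad t:=(Qq)^{-1},$$
where $I$ runs over the ideals of finite colength and $\omega$ is the usual involution of $\La$. Let $C^{[l,m]}$ be the nested Hilbert scheme of pairs $\mathfrak mI\subset J\subset I$ such that $R/I$ and $I/J$ have lengths $l$ and $m$. Its points are counted by
\begin{equation}\label{nested}
\sum_{l\ge0}|C^{[l,m]}|\,q^l=t^{-\delta}(qt)^{\binom m2}\langle\Phi_C,h_me_{n-m}\rangle .
\end{equation}

\begin{fthm}[$\doteq$ Theorem \ref{main} 1)]\label{fblow}
Assume that $\{x=0\}$ is not tangent to $C$. Let $C'$ be the strict transform of $C$ in the blow-up of the origin, and define $\Phi_{C'}$ by means of the exceptional curve. Then $\Phi_C=\nabla\Phi_{C'}$, where $\nabla$ is the Bergeron--Garsia operator.
\end{fthm}

For each $s\in\Q_{\ge0}$, the elliptic Hall algebra contains a copy of $\La$ of slope $s$, and hence gives an algebra map $\rho_s:\La\to\End\La$ (Definition \ref{rho}).

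\begin{fthm}[$\doteq$ Theorem \ref{main} 3)]\label{fmain}
Choose $y$ so that $\{y=0\}\not\subset C$. Let $s_1<\cdots<s_r$ be the values of $\mathrm{ord}\,y/\mathrm{ord}\,x$ on the branches of $C$, and let $C_i$ be the union of the branches with value $s_i$. Let $\widehat C_i$ be the strict transform of $C_i$ along the toric exceptional curve of slope $s_i$. Then
$$\Phi_C=\rho_{s_1}(\Phi_{\widehat C_1})\cdots\rho_{s_r}(\Phi_{\widehat C_r})\cdot 1 .$$
Together with the value $\Phi_C=e_n/(1-q)$ for smooth $C$, this determines $\Phi_C$ for all $C$.
\end{fthm}

\begin{frem}
Three concurrent lines give $\Phi_C=\nabla e_1^3/(1-q)^3$. Then (\ref{nested}) says that the Hilbert schemes of lengths $2,3,4$ have $1+Q$, $1+Q+Q^2$, $1+Q+4Q^2$ points, as one also sees directly. For odd $Q$, the branch $(x,y)=(\tau^4,\tau^6+\tau^9)$ gives $(1-q)\Phi_C=\rho_{3/2}(\nabla e_2)\cdot1$.
\end{frem}

The recursion of Theorem \ref{fmain} is the one that defines the DAHA superpolynomial of an algebraic link \cite{CD1,CD2}, written in the elliptic Hall algebra as in \cite{GN,KTs}. We take it as the definition of that polynomial; the normalization of the variables differs among these sources. Thus Theorem \ref{fmain} proves Cherednik's conjecture \cite{Che} that the superpolynomial is the flagged zeta function of the singularity, and it allows any number of branches. Over $\mathbb C$, it computes the weight polynomials of all $C^{[l,m]}$ and shows that they are topological invariants (Corollary \ref{poly}). These polynomials form the algebro-geometric side of the conjecture of Oblomkov--Rasmussen--Shende \cite{ORS}. The limit $q\to1$ computes the parahoric orbital integrals of $\mathfrak{gl}(n)$ over any non-archimedean local field, with no tameness assumption (Corollary \ref{orb}).

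We do not compute Khovanov--Rozansky homology. So the conjecture of \cite{ORS} is reduced here to a statement about links, but it is not settled. We also leave aside the purity of the cohomology, and the Quot scheme variant of \cite{CP,KTr}.

\section{Preliminaries}

For a finite module $U$ we write $\ell(U):=\log_Q|U|$. For commensurable modules we write $[L:L']:=\ell(L/L\cap L')-\ell(L'/L\cap L')$. The set of partitions of $n$ is $\cP_n$, and $b(\nu):=\sum_i\binom{\nu_i}2$ for a composition $\nu$. Our notation for symmetric functions is that of \cite{Mac}, and $\langle\,,\rangle$ is the Hall inner product. Square brackets denote plethystic substitution, in which $q$ and $t$ are treated as variables.

\subsection{Macdonald polynomials and the operators $\rho_s$}

In this subsection the coefficients lie in a field of characteristic zero containing nonzero elements $q,t$ with $q^it^j\neq1$ for $(i,j)\neq(0,0)$. Put $M:=(1-q)(1-t)$. The box $(i,j)$ of a partition $\la$ has weight $\chi=q^{j-1}t^{i-1}$. Let $B_\la$ be the sum, and $\nabla_\la$ the product, of these weights. Let $\tH_\la$ be the modified Macdonald polynomial. We use the operators
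$$\nabla\tH_\la=\nabla_\la\tH_\la,\qquad\Delta_z\tH_\la=\prod_{\chi}(1-z\chi)\,\tH_\la,\qquad\sP_zg=\sum_{k\ge0}z^ke_k[X/M]\,g,$$
and the ring homomorphisms $\theta_\la(g):=(\omega g)[1-MB_\la]$.

\begin{thm}[\cite{Mac,GHT}; \cite{GM} for 4)]\label{Mac}
Let $\la\in\cP_n$.
\begin{enumerate}
\item $\tH_\la[(t-1)X]$ is a nonzero multiple of $m_\la$ plus terms $m_\mu$ that are lower in the dominance order. Moreover $\langle\tH_\la,h_n\rangle=1$ and $\langle\tH_\la,e_n\rangle=\nabla_\la$.
\item $e_n[XY/M]=\sum_{\la\in\cP_n}d_\la\tH_\la[X]\tH_\la[Y]$ with nonzero scalars $d_\la$.
\item $\nabla_\la\theta_\la(\tH_\mu)=\nabla_\mu\theta_\mu(\tH_\la)$ for all partitions $\la,\mu$.
\item $\nabla\sP_{-zz'}\nabla^{-1}=\sP_z^{-1}\Delta_{z'}\sP_z\Delta_{z'}^{-1}$.\hfill$\Box$
\end{enumerate}
\end{thm}

Assertion 3) is the leading term of the Macdonald--Koornwinder duality. Assertion 4) is the five-term relation, written for the unsigned operator $\nabla$. We set
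$$\varepsilon(g):=\sum_{n\ge0}\langle g,e_n\rangle,\qquad S(g,h):=\varepsilon\bigl(\nabla(\nabla^{-1}g\cdot\nabla^{-1}h)\bigr).$$
Let $\mathcal E\subset\End\La$ be the algebra generated by the coefficients of $\sP_z$ and $\Delta_z$. It contains all multiplication operators.

\begin{prop}\label{Sform}
The symmetric form $S$ on $\La$ is non-degenerate. Each $A\in\mathcal E$ has an $S$-adjoint $A^\dagger\in\mathcal E$, and $\nabla A\nabla^{-1}\in\mathcal E$.
\end{prop}

\begin{proof}
The last assertion follows from Theorem \ref{Mac} 4). Define a form $S'$ by $S'(g,\tH_\la):=\nabla_\la\theta_\la(g)$. It is symmetric by Theorem \ref{Mac} 3). It is non-degenerate because the $\theta_\la$ are distinct characters, and $S'(1,\cdot)=\varepsilon$.

The $S'$-adjoint of $\sP_z$ is $\Delta_z$ times the scalar $\sum_kz^kh_k[1/M]$. Hence $\mathcal E$ is closed under $S'$-adjoints. Taking the adjoint of the right side of Theorem \ref{Mac} 4) only exchanges $z$ and $z'$. Therefore $\nabla g\nabla^{-1}$ is self-adjoint for every multiplication operator $g$, and
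$$S'(\nabla g,h)=S'(\nabla g\nabla^{-1}\cdot1,h)=S'(1,\nabla(g\cdot\nabla^{-1}h))=S(\nabla g,h).$$
So $S=S'$.
\end{proof}

\begin{defn}\label{rho}
For $g\in\La$ and $s\in\Q_{\ge0}$, we define $\rho_s(g)\in\mathcal E$ by the Euclidean algorithm: $\rho_0(g)$ is multiplication by $g$, and
$$\rho_{s}(g):=\nabla\rho_{s-1}(g)\nabla^{-1}\quad(s\ge1),\qquad\rho_s(g):=\rho_{1/s}(g)^\dagger\quad(0<s<1).$$
\end{defn}

The algebra $\mathcal E$ is the image of a quadrant of the elliptic Hall algebra \cite{SV}, and the two rules are its standard symmetries. We need nothing beyond Definition \ref{rho}.

\subsection{Curves and their symmetric functions}\label{curves}

Let $U$ be a finite module over a Dedekind ring whose residue fields are finite extensions of $\Bbbk$. We define $\ch U\in\La$ by letting $\langle\ch U,h_\nu\rangle$ be the number of chains of submodules of $U$ whose successive quotients have $\ell=\nu_1,\nu_2,\ldots$.

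\begin{lem}[\cite{Mac} Chapter II and III.3]\label{hall}
The above number does not depend on the order of the parts of $\nu$. Over a discrete valuation ring with residue field $\Bbbk$, the functions $\ch U$ form a basis of $\La$, indexed by the types of the modules. Replacing a factor $h_k$ of $h_\nu$ by $Q^{-\binom k2}e_k$ amounts to requiring that the corresponding quotient be semisimple.\hfill$\Box$
\end{lem}

Let $\cO,x,y$ be as in the introduction. A \emph{curve} is $C=\Spec R$ with $R=\cO/(f)$ and $x\nmid f$. It may be non-reduced or empty. Its \emph{degree} is $n:=\ell(R/xR)$. The \emph{slope} of a branch is $\mathrm{ord}\,y/\mathrm{ord}\,x\in\Q_{>0}\cup\{\infty\}$. We use the following standard facts.
\begin{itemize}
\item The element $y^d/x^m$ is integral over $R$ if and only if all slopes are $\ge m/d$.
\item If $C_1$ has the single slope $s$ and all slopes of $C_2$ exceed $s$, then $C_1\cdot C_2=s\deg C_1\deg C_2$.
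\item If all slopes are $\ge1$, then the strict transform of $C$ in the blow-up of the origin is $C'=\Spec R'$ with $R'=R[y/x]$, and $\ell(R'/R)=\binom n2$.
\end{itemize}

A \emph{lattice} is a finitely generated $R$-submodule $L$ of $W:=R[1/x]$ with $L[1/x]=W$. Since $R$ is Gorenstein, $I\mapsto L=\mathrm{Hom}_R(I,R)$ is a bijection from the ideals of finite colength to the lattices containing $1$. We have $\ell(L/R)=\ell(R/I)$. The module $L/xL$ is dual, and hence isomorphic, to $I/xI$. Thus
\begin{equation}\label{Zdef}
\bZ_C=\sum_{L\ni1}q^{\ell(L/R)}\ch(L/xL)\in\La_n[\![q]\!].
\end{equation}
For reduced $C$ we put $\Phi_C:=t^\delta\omega\bZ_C$. Here $\delta:=\ell(\widetilde R/R)$ with $\widetilde R$ the normalization, and from now on $t=(Qq)^{-1}$. Lemma \ref{hall} gives (\ref{nested}).

These definitions depend only on $C$ and the divisor $\{x=0\}$. They also apply to a finite disjoint union of germs, such as $C'$ with its exceptional divisor. In that case $\Phi$ is the product of the functions of the individual germs. A germ with residue field of degree $k$ over $\Bbbk$ enters the product after the substitution
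\begin{equation}\label{adams}
p_j\mapsto(-1)^{(k-1)j}p_{jk},\qquad(q,t)\mapsto(q^k,t^k).
\end{equation}

\subsection{Nilpotent operators with a vector}

Let $s\in\R$. An \emph{$s$-triple} $\tau=(V,y,v)$ consists of an $\R/\Z$-graded $\Bbbk$-vector space $V$ of dimension $n$, an operator $y$ of degree $s$, and a vector $v\in V_0$. It has \emph{shape} $a\in(\R/\Z)^n$ if $\dim V_r=\#\{i\mid a_i=r\}$ for all $r$. It is \emph{nilpotent} if $y$ is. It is \emph{decomposable} if $V=V'\oplus V''$ with graded $y$-stable summands such that $v\in V'$ and $V''\neq0$.

The triples of shape $a$ are the $\Bbbk$-points of a representation of $\prod_r\mathrm{GL}(V_r)$. We write $\dim\tau$ for the dimension of the orbit of $\tau$. The stabilizers are connected, so by Lang's theorem two triples in the same geometric orbit are isomorphic.

For $w\in\R^n$ and $\eta\in\R$, let $c_{w,\eta}(\tau)$ be the number of decreasing filtrations $(V^{\ge j})_{j\in\R}$ by graded subspaces such that
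$$\dim V_r^{\ge j}=\#\{i\mid a_i=r,\ w_i\ge j\},\qquad yV^{\ge j}\subset V^{\ge j+\eta},\qquad v\in V^{\ge0}.$$
This number is unchanged when $(w,\eta)$ is multiplied by a positive scalar. The next proof uses a graded form of the normal basis of \cite{AH,Tra}.

\begin{lem}\label{normal}
{\rm 1)} There are at most $|\cP_n|$ indecomposable nilpotent $s$-triples of dimension $n$, up to isomorphism.

{\rm 2)} Fix a shape. The functions $c_{w,1}$ $(w\in\Z^n)$ span the space of $\Q$-valued functions on isomorphism classes that are supported on the nilpotent triples.
\end{lem}

\begin{proof}
Let $\tau$ be nilpotent, and write $V$ as a sum of graded cyclic $\Bbbk[y]$-modules $V^{(i)}$. Each summand has a homogeneous basis $v_{i,j}$, indexed by an integer interval $\alpha_i\le j\le\beta_i$, with $yv_{i,j}=v_{i,j+1}$ and $v_{i,j}=0$ for $j>\beta_i$. Call $V^{(i)}$ \emph{marked} if $v$ has a nonzero component in it. In this case we choose the basis so that the component is $v_{i,0}$. If
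\begin{equation}\label{star}
\alpha_k\le\alpha_i\quad\text{and}\quad\beta_k\le\beta_i,
\end{equation}
then $v_{i,j}\mapsto v_{k,j}$ is a $\Bbbk[y]$-linear map. If the two summands are distinct and marked, this map is graded, and replacing $V^{(i)}$ by its graph unmarks $V^{(k)}$. So we may assume that the marked intervals satisfy
$$\alpha_1<\cdots<\alpha_r\le0\le\beta_r<\cdots<\beta_1 .$$
An indecomposable $\tau$ has no other summands. It is then determined by the partition of $n$ with Frobenius coordinates $(-\alpha_i\mid\beta_i)$. This proves 1).

For 2), start from the empty interval $[0,-1]$ and enlarge it one point at a time, passing through $[\alpha_r,\beta_r],\ldots,[\alpha_1,\beta_1]$. On the way to each of these intervals, move the left end first and the right end afterwards. Beyond $[\alpha_1,\beta_1]$, move only the left end. Index each unmarked summand by the interval of the right length in this chain. Then any two intervals are nested, and every $k$ with $\beta_k\ge0$ satisfies (\ref{star}) for some marked $i$. Giving $v_{i,j}$ the weight $j$ defines $w\in\Z^n$ with $c_{w,1}(\tau)>0$.

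We claim that the map
$$\End(V)^{\ge0}\longrightarrow\End(V)^{\ge1}\oplus V^{\ge0},\qquad A\mapsto([A,y],Av)$$
is surjective. The cokernel of the first component is dual to the space of $\Bbbk[y]$-linear endomorphisms of negative weight. A nonzero such map $V^{(i)}\to V^{(k)}$ forces $\alpha_k<\alpha_i$ and $\beta_k<\beta_i$, which is impossible for nested intervals. The kernel of the first component contains the maps given by (\ref{star}) and their composites with powers of $y$. These send $v$ to every $v_{k,j}$ with $j\ge0$. The claim follows.

The map is homogeneous for the $\R/\Z$-grading, so it is also surjective in degree $0$. Hence the orbit of $(y,v)$ under the graded automorphisms that preserve the filtration is dense among all pairs compatible with the filtration. Consequently $c_{w,1}(\tau')\neq0$ implies that $\tau'$ is nilpotent, and that $\tau'\cong\tau$ or $\dim\tau'<\dim\tau$. Induction on $\dim\tau$ gives 2).
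\end{proof}

\begin{lem}\label{fourier}
If $s\in\Z$ and $\eta\le0$, then $c_{w,\eta}$ is a $\Q$-linear combination of functions $c_{w',0}$.
\end{lem}

\begin{proof}
These functions are products over the graded pieces, and we regard $V_r$ $(r\neq0)$ as carrying the zero vector. So we may ignore the grading. On $\End V\oplus V$, the function $c_{w,\eta}$ is a sum over flags of the indicator functions of subspaces $\mathfrak h\oplus V^{\ge0}$, where $\mathfrak h$ contains the parabolic subalgebra of the flag. Then $\mathfrak h^\perp$ consists of nilpotent operators. So the Fourier transform of $c_{w,\eta}$ is supported on the nilpotent triples with underlying space $V^*$.

By Lemma \ref{normal} 2), this transform is a combination of sums over flags of indicator functions of subspaces $(\text{nilradical})\oplus(\text{a step of the flag})$. The inverse transform of each such sum is a multiple of some $c_{w',0}$.
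\end{proof}

\section{Main results}

We write $\Phi^y_C$ for the function obtained by exchanging the roles of $x$ and $y$.

\begin{defn}
Let $C$ have the single slope $s<\infty$. Blow up the origin. As long as the strict transform of $C$ passes through a node of the total transform of $\{xy=0\}$, blow up that node. Each step is a step of the Euclidean algorithm for $s$. We denote by $\widehat C$ the final strict transform, equipped with the last exceptional curve.
\end{defn}

\begin{thm}\label{main}
Let $C$ and $D$ be reduced curves. In {\rm 2)} and {\rm 3)}, assume that they do not contain $\{y=0\}$.
\begin{enumerate}
\item If all slopes of $C$ are $\ge1$, then $\Phi_C=\nabla\Phi_{C'}$.
\item If every slope of $C$ is smaller than every slope of $D$, then
$$\varepsilon(\Phi_{C\cup D})=S(\Phi^y_C,\Phi_D).$$
\item If $C$ has the single slope $s$ and all slopes of $D$ exceed $s$, then
$$\Phi_{C\cup D}=\rho_s(\Phi_{\widehat C})\,\Phi_D.$$
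\end{enumerate}
\end{thm}

\begin{proof}
See \S\ref{mainproof}.
\end{proof}

\begin{rem}\label{hist}
The Euler characteristics of the $C^{[l,m]}$ were predicted by Oblomkov--Shende \cite{OS}. Maulik \cite{Mau} determined them by an induction on blow-ups, building on \cite{DHS}. The limit $q\to1$ of Theorem \ref{fmain} is due to Kivinen--Tsai \cite{KTs} in the tame case, and they proposed the deformation by the elliptic Hall algebra. The function $\bZ_C$ is studied by Kivinen--Trinh \cite{KTr}, and \cite{ORS,KTr} contain two-parameter calculations for curves $x^m=y^n$. The sheaves constructed in \cite{GKO} lead one to expect Theorem \ref{main} 1). The use of $\nabla$ and $S$ as a modular pair comes from refined Chern--Simons theory \cite{AS}.

Our proof has three borrowed ingredients. In \S\ref{hom} we adapt the descent argument of Waldspurger \cite{Wal} and DeBacker \cite{DeB} to Moy--Prasad filtrations carrying a vector. In \S\ref{pair} and \S\ref{tri} we recognize Macdonald polynomials by orthogonality and triangularity, following the strategy of Mellit \cite{Mel1}; see also \cite{CM}. There $Q$ is one of the two Macdonald parameters, whereas here $Q^{-1}$ is their product. Finally, Tate's functional equation is applied to reduced orders by Yun \cite{Yun}, and we apply it to non-reduced ones.
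\end{rem}

\subsection{A homogeneity theorem}\label{hom}

Let $C$ be a curve of degree $n$, and let $s>0$ be real. An \emph{$s$-filtration} is a decreasing, left-continuous family of lattices $(L_r)_{r\in\R}$ such that
$$L_{r+1}=xL_r,\qquad yL_r\subset L_{r+s},\qquad1\in L_0.$$
The quotients $L_r/L_{r+}$ are $\Bbbk$-vector spaces, and $x$ identifies those indexed by $r$ and $r+1$. With the action of $y$ and the class of $1$, they form an $s$-triple $\gr L$ of dimension $n$. We put
$$N^s_\tau(C):=\sum_{\gr L\cong\tau}q^{\ell(L_0/R)},\qquad N^s_a(C):=\sum_{\tau\text{ of shape }a}N^s_\tau(C).$$
Suppose that the distinct entries of $a$ have multiplicities $\nu_1,\nu_2,\ldots$. By Lemma \ref{hall},
\begin{align}
N_a^s(C)&=Q^{-b(\nu)}\langle\bZ_C,e_\nu\rangle&&\text{for small }s>0,\label{start}\\
N_a^1(C)&=q^{\binom n2}\langle\bZ_{C'},h_\nu\rangle&&\text{if all slopes are}\ge1.\label{end}
\end{align}
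A \emph{universal combination} is a finite $\Q[q^{\pm1}]$-linear combination whose coefficients may depend on $Q$, but not on $\cO$ or $C$.

\begin{lem}\label{perturb}
Fix $a$ and $s$. For all sufficiently small $w\in\R^n$ and $\eta\in\R$, every curve of degree $n$ satisfies
$$N^{s+\eta}_{a+w}=q^{-\#\{i\mid a_i=0,\ w_i<0\}}\sum_{\tau\text{ of shape }a}c_{w,\eta}(\tau)N^s_\tau .$$
\end{lem}

\begin{proof}
Let $\Sigma\subset\R$ be the preimage of $\{0,a_i,a_i+s\}_i$. Choose $\epsilon>0$ so that distinct points of $\Sigma$ are more than $4\epsilon$ apart, and let $|w_i|,|\eta|<\epsilon$.

Given an $(s+\eta)$-filtration $L'$ of shape $a+w$, put $L_r:=L'_{r-\epsilon}=L'_{r-2\epsilon}$ for $r\in\Sigma$. This defines an $s$-filtration $L$ of shape $a$. The lattices $L'_{r+j}$ with $|j|\le\epsilon$ induce one of the filtrations of $\gr L$ counted by $c_{w,\eta}$. Conversely, taking preimages recovers $L'$ from $L$ and any such filtration. Finally, $\ell(L_0/L'_0)=\#\{i\mid a_i=0,\ w_i<0\}$.
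\end{proof}

\begin{lem}\label{split}
{\rm 1)} If all slopes of $C$ exceed $s$, then $N^s_\tau(C)=0$ unless $\tau$ is nilpotent.

{\rm 2)} Let $C$ have the single slope $s$, and let all slopes of $D$ exceed $s$. Let $\tau_1$ and $\tau_2$ be the parts of $\tau$ on which $y$ is invertible and nilpotent, respectively. Then
$$N^s_\tau(C\cup D)=q^{s\deg C\deg D}N^s_{\tau_1}(C)N^s_{\tau_2}(D),$$
where a factor is zero if the dimension of the triple differs from the degree of the curve.
\end{lem}

\begin{proof}
For 1), choose $m/d>s$ such that $y^d/x^m$ is integral. For each $s$-filtration there is a constant $c$ with $y^{dk}L_0\subset x^{mk-c}L_0$ for all $k$. Hence $y^{dk}$ kills $\gr L$ for large $k$.

For 2), write $s=m/d$ and $u=y^d/x^m$, and let $R$ be the ring of $C\cup D$. Every $L_r$ is a module over $R[u]$, which is finite over $R$ and hence is a product of local rings. The element $u$ is a unit on the branches of $C$ and topologically nilpotent on those of $D$. So $R[u]$ contains the idempotent separating $C$ from $D$, and each $s$-filtration is a direct sum of $s$-filtrations for $C$ and $D$. The colength of $R$ in the product of the two rings is $C\cdot D$.
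\end{proof}

\begin{prop}\label{homog}
Let $0<s<s'$. On the curves whose slopes are all $\ge s'$, each $N_\tau^s$ is a universal combination of the functions $N^{s'}_{\tau'}$. It is also a universal combination of the functions $N_a^\sigma$, for some $\sigma<s'$ that can be taken arbitrarily close to $s'$.
\end{prop}

\begin{proof}
We make two observations, for any $\sigma>0$.

(i) For all $\sigma'$ close enough to $\sigma$, every $N_a^{\sigma'}$ is a universal combination of the $N^\sigma_{\tau'}$. This follows from Lemma \ref{perturb} and the compactness of $(\R/\Z)^n$.

(ii) If $\sigma<s'$, then on our curves each $N^\sigma_{\tau'}$ is a universal combination of the $N_a^{\sigma+\eta}$, for all small $\eta>0$. Indeed, we may assume that $\tau'$ is nilpotent by Lemma \ref{split} 1). Then Lemma \ref{normal} 2) and Lemma \ref{perturb} apply, because $c_{w,1}=c_{\eta w,\eta}$.

Consider the set of $\sigma\in(s,s')$ for which $N_\tau^s$ is, on our curves, a universal combination of the $N_a^\sigma$. It is non-empty by (ii). If its supremum were smaller than $s'$, then (i) and (ii) applied at the supremum would produce a larger element. So the supremum is $s'$. One more application of (i) gives the first assertion.
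\end{proof}

\begin{cor}\label{Texists}
There is an operator $\sT(q)\in\End(\La_n)\otimes\Q[q^{\pm1}]$, depending only on $n$ and $Q$, such that $\bZ_C=\sT(q)\bZ_{C'}$ for every curve of degree $n$ whose slopes are all $\ge1$.
\end{cor}

\begin{proof}
By (\ref{start}) and Proposition \ref{homog}, each coefficient of $\bZ_C$ is a universal combination of functions $N_a^{1+\eta}$, with $\eta<0$ as close to $0$ as we like. By compactness, Lemma \ref{perturb} expresses each of these as a power of $q$ times a sum $\sum_\tau c_{w,\eta}(\tau)N^1_\tau$. Lemma \ref{fourier} replaces $c_{w,\eta}$ by functions $c_{w',0}$, in which $w'$ may be taken small. A second use of Lemma \ref{perturb} gives a universal combination of functions $N^1_{a'}$. Now apply (\ref{end}).
\end{proof}

\begin{prop}\label{dimbound}
Let $s>0$ be rational. The functions $N_\tau^s$, with $\tau$ nilpotent of dimension $n$, span a space of dimension at most $|\cP_n|$ over $\Q(\!(q)\!)$.
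\end{prop}

\begin{proof}
Write $s=m/d$. For an $s$-filtration $L$, the family $L_{\lceil dr\rceil/d}$ is again an $s$-filtration, and $L$ corresponds to a $y$-stable flag in the triple of this coarser filtration. So it suffices to consider the finitely many nilpotent triples graded by $\frac1d\Z/\Z$. For these, let $\overline N_\tau$ be the sum of $q^{\deg L}$ over the filtrations with $\gr L\cong\tau$, where
$$\deg L:=\frac1d\sum_{j=0}^{d-1}[L_{j/d}:R].$$
It differs from $N^s_\tau$ by a power of $q^{1/d}$ that depends only on $\tau$.

Let $\tau=(V',y,v)\oplus V''$ be decomposable. We count pairs $(L,U)$, where $U\subset\gr L$ is a graded $y$-stable subspace containing the class of $1$, such that $U\cong(V',y,v)$ and $(\gr L)/U\cong V''$. The preimages $L^1_r\subset L_r$ of $U$, for $r\in\frac1d\Z$, form an $s$-filtration with $\deg L^1=\deg L-\frac1d\dim V''$. The pair $(L,U)$ is equivalent to $L^1$ together with the $y$-stable subspace $\bigoplus_rL_{r+1/d}/L^1_{r+1/d}$ of $\gr L^1$. This subspace is a shift of $V''$, and the quotient by it is $(V',y,v)$. Counting in the two ways gives a relation
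$$\sum_{\tau'}k_{\tau\tau'}\overline N_{\tau'}=q^{\dim V''/d}\sum_{\tau'}k'_{\tau\tau'}\overline N_{\tau'},$$
with integer coefficients, in which all $\tau'$ are nilpotent.

We have $k_{\tau\tau}>0$. If $k_{\tau\tau'}\neq0$ and $\tau'\not\cong\tau$, then $\tau'$ degenerates to $\tau$, so that $\dim\tau'>\dim\tau$. Hence the relations attached to the decomposable $\tau$ are linearly independent at $q=0$, and therefore linearly independent. Lemma \ref{normal} 1) completes the proof.
\end{proof}

\subsection{An integral pairing}\label{pair}

Since $\sT$ is universal, we may compute it in equal characteristic. Put $O:=\Bbbk[\![x]\!]$ and $F:=\Bbbk(\!(x)\!)$. For a monic $f\in F[u]$ of degree $n\ge1$, let $f^\flat(u):=x^nf(u/x)$. If $f\in O[u]$, we write $\bZ_f(q)$ for the series (\ref{Zdef}) of the ring $O[u]/(f)$. This ring is the blow-up of $O[u]/(f^\flat)$, so
\begin{equation}\label{flat}
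\bZ_{f^\flat}(q)=\sT(q)\bZ_f(q).
\end{equation}
In this subsection and the next, $q$ is a transcendental real number such that $Q^{-1/n}<t<1$. Then also $0<q<1$. The sign $\sim$ means equality up to a nonzero factor that depends only on $n,Q,q$. We put $\sT':=\omega\sT(q)\omega$.

\begin{prop}\label{adj}
We have $(\sT'\otimes1)\,e_n[XY/M]\sim(1\otimes\sT')\,e_n[XY/M]$.
\end{prop}

\begin{proof}
Let $G=\mathrm{GL}(n,F)$ and $\mathfrak g=\mathfrak{gl}(n,F)$. We give $\mathfrak{gl}(n,O)$ and $O^n$ volume one, and we use the Haar measure on $G$ that agrees with the measure of $\mathfrak g$ on $\mathrm{GL}(n,O)$. For a composition $\mu$ of $n$, let $\fp_\mu\subset\mathfrak{gl}(n,O)$ be the standard parahoric order, $\fu_\mu$ its radical, and $P_\mu$ its group of units.

Let $\xi_f\in\mathfrak g\oplus F^n$ be the pair formed by the companion matrix of $f$ and the first basis vector. For a $P_\mu$-stable lattice $\fa\subset\mathfrak g$, we set
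$$J_q(\fa)(f):=\sum_{g\in G/P_\mu}q^{-\val\det g}\,\mathbf 1_{\fa\oplus O^n}(g^{-1}\xi_f).$$
By (\ref{Zdef}) and Lemma \ref{hall}:
\begin{itemize}
\item $J_q(\fp_\mu)(f)$ equals $\langle\bZ_f(q),h_\mu\rangle$ if $f\in O[u]$, and is zero otherwise;
\item $J_q(\fu_\mu)(f)$ equals $Q^{-b(\mu)}\langle\bZ_f(q),e_\mu\rangle$ if $f\in u^n+xO[u]$, and is zero otherwise;
\item $J_q(x^{-1}\fa)(f)=q^{-\binom n2}J_q(\fa)(f^\flat)$.
\end{itemize}

The map $(g,f)\mapsto g\xi_f$ is an isomorphism of varieties onto the open set of pairs whose vector is cyclic. It pulls the volume form back to $\det g\,dg\,df$ times a nowhere vanishing polynomial in the coefficients of $f$, which must be constant.

Let $\fb$ be a $P_\nu$-stable lattice, and put $\Omega(\fa,\fb):=\int J_q(\fa)J_t(\fb)\,df$. We write the sum defining $J_t(\fb)$ as an integral over $G$. Since $(qt)^{\val\det g}=|\det g|$, the change of variables above gives
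$$\Omega(\fa,\fb)\sim\frac1{\vol P_\nu}\sum_{g\in G/P_\mu}q^{-\val\det g}\vol(g\fa g^{-1}\cap\fb)\vol(gO^n\cap O^n).$$
All terms are non-negative, so no question of convergence has arisen so far. Let $\ell^+(g)$ and $\ell^-(g)$ be the colengths of $gO^n\cap O^n$ in $gO^n$ and in $O^n$. Then
\begin{equation}\label{mono}
\Omega(\fa,\fb)\sim\sum_{g\in P_\nu\backslash G/P_\mu}q^{\ell^+(g)}t^{\ell^-(g)}\frac{\vol(g\fa g^{-1}\cap\fb)}{\vol(gP_\mu g^{-1}\cap P_\nu)}.
\end{equation}
Let $K$ and $K^0$ be the integrals of $\bZ_f(q)\otimes\bZ_f(t)$ over the monic $f$ in $O[u]$ and in $u^n+xO[u]$, respectively. We draw three conclusions from (\ref{mono}).

\emph{First}, take $\fa=\fp_\mu$ and $\fb=\fp_\nu$. Two periodic chains of lattices have a common adapted basis. Hence the double cosets correspond to arrays $(n_{ijm})$ of non-negative integers, with $m\in\Z$ and with marginals $\mu_i$ and $\nu_j$. The order $g\fp_\mu g^{-1}\cap\fp_\nu$ has semisimple quotient $\prod\mathrm{Mat}(n_{ijm},\Bbbk)$. So the summand of (\ref{mono}) is
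$$\prod_{i,j,m}\frac{z_m^{n_{ijm}}}{(1-qt)\cdots(1-(qt)^{n_{ijm}})},\qquad z_m:=\begin{cases}q^m&(m\ge0)\\t^{-m}&(m<0).\end{cases}$$
Since $\sum_mz_m=(1-qt)/M$, Euler's identity gives $K\sim h_n[XY/M]$. In particular, $K$ and $K^0$ converge, and $K$ is a non-degenerate tensor.

\emph{Second}, by (\ref{flat}) we have
$$\Omega(x^{-1}\fp_\mu,\fp_\nu)\sim\langle(\sT(q)\otimes1)K,h_\mu\otimes h_\nu\rangle.$$
In (\ref{mono}), the substitution $g\mapsto{}^{\mathtt t}g^{-1}$ exchanges $\ell^+$ and $\ell^-$ and reverses the compositions $\mu$ and $\nu$. Hence exchanging $q$ and $t$ only rescales $(\sT(q)\otimes1)K$. The same holds for $K$, so $\sT(q)\sim\sT(t)$.

\emph{Third}, let $\fa^\perp:=\{A\in\mathfrak g\mid\mathrm{tr}(A\fa)\subset xO\}$. Then $\fp_\mu^\perp=\fu_\mu$, $\vol\fp_\mu\sim Q^{b(\mu)}$, and
$$\vol(\fa^\perp\cap\fb^\perp)\sim\vol(\fa+\fb)^{-1}=\frac{\vol(\fa\cap\fb)}{\vol\fa\,\vol\fb}.$$
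Applying this to each term of (\ref{mono}), we find for $k=0,1$ that
$$Q^{b(\mu)+b(\nu)}\,\Omega(\fu_\mu,x^{-k}\fu_\nu)\sim\Omega(x^{-k}\fp_\mu,\fp_\nu).$$
This says that $(\omega\otimes\omega)K^0\sim K$ and $(\omega\otimes\omega\sT(t))K^0\sim(\sT(q)\otimes1)K$.

Combining the last two conclusions, we get $(1\otimes\sT')K\sim(\sT(q)\otimes1)K$. Applying $\omega\otimes1$ gives the assertion.
\end{proof}

\subsection{Triangularity from non-reduced curves}\label{tri}

Let $f=\prod_{i=1}^r(u-c_i)^{\mu_i}$ with distinct $c_i\in O$ and $\mu\in\cP_n$. We say that $f$ has \emph{pattern} $\mu$. Write $f=f_1f_2$ with $f_1=\prod_i(u-c_i)$. Let $\partial_k$ be the adjoint of multiplication by $h_k[(1-t)X]$.

\begin{lem}\label{conv}
The series $\bZ_f(q)$ converges.
\end{lem}

\begin{proof}
The ring $O[u]/(f)$ has finite index in $\overline R=\prod_iO[u]/(u-c_i)^{\mu_i}$. The map $L\mapsto\overline RL$ has bounded fibers and changes lengths by a bounded amount. So it suffices to count the ideals of $O[u]$ that contain $u^k$, for $k\le n$.

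Let $I$ be such an ideal, and let $I':=(I:u)$. Define $j$ and $j'$ by $(I,u)=(x^j,u)$ and $(I',u)=(x^{j'},u)$. Then $I=uI'+O(x^j+uh)$, where $h\in O[u]/I'$ is any solution of $uh=-x^j$. There are $Q^{j'}$ solutions if $j\ge j'$, and none otherwise. Hence the counting series is
$$\sum_{j_1\ge\cdots\ge j_k\ge0}Q^{j_2+\cdots+j_k}q^{j_1+\cdots+j_k}=\prod_{i=1}^k\frac1{1-Q^{-1}t^{-i}}.$$
It converges because $Q^{-1/n}<t<1$.
\end{proof}

\begin{prop}\label{peel}
We have $\partial_k\bZ_f=0$ for $k>r$, and $\partial_r\bZ_f$ is a nonzero multiple of $\bZ_{f_2}$.
\end{prop}

\begin{proof}
Put $R=O[u]/(f)$ and $W=R[1/x]$. Let $W_2=f_1W$ be the radical of $W$, and let $W_1=W/W_2=F^r$. For a lattice $L$, let $L_1$ be its image in $W_1$, and let $L_2=L\cap W_2$. We normalize the additive measures so that $R$, $R_1$ and $R_2=f_1R$ have volume one. The group $\Gamma=1+W_2$ inherits a Haar measure from $W_2$. Let $\Gamma_L$ be the stabilizer of $L$ in $\Gamma$. We define
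$$\bZ^\vee:=\sum_{L\in\Gamma\backslash\{L\,\mid\,L_1\subset R_1\}}\mathrm{wt}(L)\ch(L/xL),\qquad\mathrm{wt}(L):=\frac{t^{-[L:R]}}{\vol\Gamma_L}.$$

We first show that $\bZ^\vee$ is a positive multiple of $\bZ_f$. For $\zeta\in W_1^\times$, put $\psi(\zeta):=t^{\sum_i\mu_i\val\zeta_i}$. On $W^\times$ we use the Haar measure $d\zeta/|\mathrm{Nm}\,\zeta|$, and $d^\times\zeta$ denotes the quotient measure on $W_1^\times=W^\times/\Gamma$. The $W^\times$-orbit of a lattice $L$ contributes to $\bZ_f$ and to $\bZ^\vee$ the function $\ch(L/xL)/\vol(\Aut L)$, multiplied respectively by
$$q^{[L:R]}\vol(L_2)\int_{L_1}\psi(\zeta)^{-1}d\zeta\qquad\text{and}\qquad t^{-[L:R]}\int_{L_1^*}\psi(\zeta)\,d^\times\zeta .$$
Here $L_1^*=\{\zeta\mid\zeta L_1\subset R_1\}$ is the dual of $L_1$ for the form $\sum_i\zeta_i\zeta'_i/f_1'(c_i)$. The Fourier transform of $\mathbf 1_{L_1}$ is $\vol(L_1)\mathbf 1_{L_1^*}$.

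Since $Q^{-1}<t^{\mu_i}<1$, both integrals converge. Tate's local functional equation \cite{Tat}, applied in each coordinate, gives
$$\int_{L_1}\psi^{-1}d\zeta=c\,\vol(L_1)\int_{L_1^*}\psi\,d^\times\zeta$$
with a constant $c$ independent of $L$, which is necessarily positive. As $\vol(L_1)\vol(L_2)=Q^{[L:R]}$, we obtain $\bZ_f=c\,\bZ^\vee$.

For $L$ with $L_1\subset R_1$, let $L^0\subset L$ be the preimage of $xR_1$. Consider the inhomogeneous function $\bZ^0:=\sum_L\mathrm{wt}(L)\ch(L^0/xL)$. We claim that
\begin{equation}\label{rot}
\bZ^0[X+1]=\bZ^\vee[tX+1].
\end{equation}
The coefficient of $m_\nu$ on the left is the weighted count, modulo $\Gamma$, of pairs of lattices with $xL\subset L'\subset L^0$, together with a flag of type $\nu$ in $L'/xL$. Put $\widetilde L=x^{-1}L'$. The same data consist of a lattice $\widetilde L$ with $\widetilde L_1\subset R_1$, a lattice $x\widetilde L\subset L\subset\widetilde L$, and a flag of type $\nu$ in $\widetilde L/L$. The stabilizer of the whole chain is unchanged, and $t^{-[L:R]}=t^{|\nu|}t^{-[\widetilde L:R]}$. This proves (\ref{rot}).

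It follows that $\bZ^0[X]=\bZ^\vee[tX+1-t]$. So the component of $\bZ^0$ of degree $n-k$ is $t^{n-k}\partial_k\bZ^\vee$. Now $L/L^0$ embeds in $R_1/xR_1$, which has length $r$. Hence $\partial_k\bZ^\vee=0$ for $k>r$.

By Nakayama's lemma, $\ell(L/L^0)=r$ holds if and only if $L_1=R_1$, and then $L^0/xL\cong L_2/xL_2$. The $\Gamma$-orbit of such an $L$ has exactly
$$\vol(L\cap\Gamma)/\vol\Gamma_L=Q^{[L:R]}/\vol\Gamma_L$$
members that contain $1$. The lattices that contain $1$ and satisfy $L_1=R_1$ are the sums $R+L_2$ with $L_2\supset R_2$, and $R_2\cong O[u]/(f_2)$. Therefore
$$t^{n-r}\partial_r\bZ^\vee=\sum_{L_2\supset R_2}(Qt)^{-\ell(L_2/R_2)}\ch(L_2/xL_2)=\bZ_{f_2}.\qedhere$$
\end{proof}

\begin{cor}\label{triang}
Let $\preceq$ be the lexicographic order, and let $\la\in\cP_n$. The span of $\{\tH_\kappa\}_{\kappa\preceq\la}$ equals the span of the functions $\omega\bZ_f$ such that $f$ has a pattern $\mu$ with $\mu'\preceq\la$. It is stable under $\sT'$.
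\end{cor}

\begin{proof}
The pattern of $f_2$ is obtained from $\mu$ by removing the first column. So repeated use of Proposition \ref{peel} shows that $\langle\bZ_f,h_\nu[(1-t)X]\rangle$ vanishes for $\nu\succ\mu'$ and is nonzero for $\nu=\mu'$. Up to sign, this number is the coefficient of $m_\nu$ in $(\omega\bZ_f)[(t-1)X]$. Theorem \ref{Mac} 1) now gives the first assertion. The second follows from (\ref{flat}), because $f$ and $f^\flat$ have the same pattern.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{mainproof}

By Corollary \ref{triang}, the matrix of $\sT'$ in the basis $\{\tH_\la\}$ is triangular. By Proposition \ref{adj} and Theorem \ref{Mac} 2), its $(\la,\mu)$-entry vanishes if and only if its $(\mu,\la)$-entry does. Hence it is diagonal.

A lattice $L$ for $f^\flat$ has semisimple $L/xL$ exactly when it is a lattice for the blow-up. So Lemma \ref{hall} gives
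$$\langle\bZ_{f^\flat},e_n\rangle=(Qq)^{\binom n2}\langle\bZ_f,h_n\rangle.$$
The functions $\bZ_f$ span $\La_n$ by Corollary \ref{triang}. Thus $\langle\sT'g,h_n\rangle=t^{-\binom n2}\langle g,e_n\rangle$ for all $g\in\La_n$. Taking $g=\tH_\la$, we obtain
$$\sT'=t^{-\binom n2}\nabla .$$
This holds for infinitely many real $q$, and hence as an identity of rational functions. From now on $q$ is formal again, and the scalars are $\Q(\!(q)\!)$. Since $\delta(C)=\delta(C')+\binom n2$, Corollary \ref{Texists} gives Theorem \ref{main} 1).

We turn to 2). In the following claims, $\cO,x,y$ are fixed, and all curves are reduced with finite slopes.

\begin{claim}\label{span}
For every $s$, the functions $\Phi_D$ of the curves of degree $n$ whose slopes exceed $s$ span $\La_n$.
\end{claim}

\begin{proof}
For $\la\in\cP_n$, let $D_\la$ be a union of distinct smooth curves $x=u_iy^{\la_i}$, with $u_i\in\cO^\times$. For every lattice $L$, the module $L/xL$ is an iterated extension of cyclic modules of lengths $\la_i$. Hence its type dominates $\la$. The normalization gives the type $\la$ itself. By Lemma \ref{hall}, the functions $\bZ_{D_\la}$ form a basis of $\La_n$.

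Now make this construction at the infinitely near point with parameters $(x,y/x^k)$, where $k>s$, and blow down $k$ times. By 1), this applies the invertible operator $\nabla^k$.
\end{proof}

\begin{claim}\label{linear}
Fix $C$ and $n$. There is a linear map that sends $\Phi_D$ to $\Phi_{C\cup D}$ for every $D$ of degree $n$ whose slopes exceed those of $C$.
\end{claim}

\begin{proof}
We may assume that $C$ is non-empty. We may also replace $\Phi$ by $\bZ$, because $C\cdot D$ does not depend on $D$. Let $s_1<\cdots<s_k$ be the slopes of $C$, and let $C_{>s}$ be the union of the branches of slope $>s$.

By (\ref{start}) and Proposition \ref{homog}, the coefficients of $\bZ_{C\cup D}$ are combinations of the $N_\tau^{s_1}(C\cup D)$. By Lemma \ref{split}, they are combinations of the $N_\tau^{s_1}(C_{>s_1}\cup D)$, with scalars independent of $D$. Repeat these two steps at $s_2,\ldots,s_k$. We find that the coefficients of $\bZ_{C\cup D}$, as functions of $D$, lie in the span $\mathcal V$ of the functions $N_\tau^{s_k}(D)$ with $\tau$ nilpotent.

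The $|\cP_n|$ coefficients of $\bZ_D$ also lie in $\mathcal V$, by Proposition \ref{homog}. They are linearly independent by Claim \ref{span}. So they span $\mathcal V$ by Proposition \ref{dimbound}.
\end{proof}

By (\ref{nested}), the series $\varepsilon(\Phi_{C\cup D})$ does not depend on the coordinates. Suppose first that the slopes of $C$ are $<1$ and those of $D$ are $>1$. Then $C'$ and $D'$ are disjoint. Apply 1) to $C\cup D$, $C$ and $D$, with the divisors $x+y=0$, $y=0$ and $x=0$ respectively. This gives
$$\varepsilon(\Phi_{C\cup D})=\varepsilon(\nabla(\Phi_{C'}\Phi_{D'})),\qquad\Phi_C^y=\nabla\Phi_{C'},\qquad\Phi_D=\nabla\Phi_{D'},$$
which is 2) in this case.

Next, fix $C$ with slopes $<1$, and fix the degree of $D$. Both sides of 2) are linear in $\Phi_D$ by Claim \ref{linear}, and they agree on a spanning set by Claim \ref{span}. So 2) holds whenever the slopes of $C$ are $<1$.

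Finally, fix any $D$, and use the two claims with $x$ and $y$ exchanged. Both sides are linear in $\Phi^y_C$ in each degree, and they agree on the spanning set given by curves $C$ with small slopes. This proves 2).

We prove 3) by induction along the Euclidean algorithm, for all $\cO$ at once. If $s=1$, then $C'=\widehat C$ is disjoint from $D'$, and 1) gives
$$\Phi_{C\cup D}=\nabla(\Phi_{\widehat C}\cdot\nabla^{-1}\Phi_D).$$
If $s>1$, then $C'$ and $D'$ lie at the point with parameters $(x,y/x)$, where all slopes have dropped by one. By 1) and the induction hypothesis,
$$\Phi_{C\cup D}=\nabla\rho_{s-1}(\Phi_{\widehat C})\nabla^{-1}\Phi_D.$$
If $s<1$, let $A$ be any reduced curve with slopes $<s$. We apply 2) twice, and then the induction hypothesis with $x$ and $y$ exchanged:
$$S(\Phi_A^y,\Phi_{C\cup D})=\varepsilon(\Phi_{A\cup C\cup D})=S(\Phi^y_{A\cup C},\Phi_D)=S\bigl(\rho_{1/s}(\Phi_{\widehat C})\Phi^y_A,\Phi_D\bigr).$$
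The functions $\Phi_A^y$ span $\La$ by Claim \ref{span}. By Proposition \ref{Sform}, we conclude that $\Phi_{C\cup D}=\rho_{1/s}(\Phi_{\widehat C})^\dagger\Phi_D$. This proves 3), and with it Theorem \ref{main}.

\subsection{Applications of Theorem \ref{main}}

Repeated use of Theorem \ref{main} 3) gives the formula of Theorem \ref{fmain}. Each $\Phi_{\widehat C_i}$ is a product of local terms as in (\ref{adams}). If $C$ is singular, the germs of $\widehat C_i$ have smaller delta invariant than $C$, so the recursion ends at smooth germs. For these, all ideals are principal and $\bZ_C=h_n/(1-q)$. This completes the proof of Theorem \ref{fmain}.

We call $C$ \emph{split} if all points met in the recursion have residue field $\Bbbk$. The recursion is then recorded by a finite tree, labelled by the slopes and by the degrees of the final smooth germs.

\begin{cor}\label{poly}
{\rm 1)} For a split reduced curve, $|C^{[l,m]}|$ is the value at $Q$ of a polynomial that depends only on $l$, $m$ and the labelled tree.

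{\rm 2)} For a reduced complex plane curve germ, the Hodge--Deligne polynomial $E(C^{[l,m]};u,v)$ is the value of the same polynomial at $uv$. It depends only on the embedded topological type of $C$.
\end{cor}

\begin{proof}
The tree determines $\delta$. It also determines $\Phi_C$ as a symmetric function with coefficients in $\Q[q^{\pm1},t^{\pm1},(1-q^it^j)^{-1}]$. Substitute $t=(Qq)^{-1}$ in (\ref{nested}) and expand in $q$. This expresses $|C^{[l,m]}|$ as a rational function of $Q$. Unramified base change preserves the tree, so the function takes integer values at infinitely many integers. Hence it is a polynomial.

A complex germ can be defined by a polynomial. We spread it out, together with the blow-ups and coordinates of the recursion, over a finitely generated ring, so that all fibers over finite fields are split with the same tree. Katz's theorem \cite[Appendix]{HRV} says that a variety with a polynomial-count spreading out has that polynomial, evaluated at $uv$, as its Hodge--Deligne polynomial. If $x$ and all the coordinates $y$ are chosen generically, the tree depends only on the equisingularity class of $C$, that is, on its embedded topological type.
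\end{proof}

\begin{rem}
By \cite{MY,MS}, the case $m=0$ gives the virtual weight polynomials of the graded pieces of the perverse filtration on the cohomology of the compactified Jacobian. The conjecture of \cite{ORS} now amounts to saying that the right sides of (\ref{nested}) give the Poincar\'e series of the Khovanov--Rozansky homology of the link. Formulas of this kind for link homology are known for torus knots \cite{Mel2} and for some of their cables \cite{CGHM}.
\end{rem}

Now let $F$ be any non-archimedean local field, with ring of integers $O$, uniformizer $x$ and residue field $\Bbbk$. Let $\gamma\in\mathfrak{gl}(n,O)$ have square-free characteristic polynomial. Then $C=\Spec O[\gamma]$ is a disjoint union of reduced curves. Write $F[\gamma]=\prod_{i=1}^rF_i$, where $F_i$ has uniformizer $\pi_i$ and residue degree $k_i$. Let $\Pi\cong\Z^r$ be the group generated by the $\pi_i$.

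\begin{cor}\label{orb}
Let $\mathrm{Sp}_\gamma$ be the set of $\gamma$-stable $O$-lattices in $F^n$. Then
$$\sum_{L\in\Pi\backslash\mathrm{Sp}_\gamma}\ch(L/xL)=Q^\delta\lim_{q\to1}\ \prod_{i=1}^r(1-q^{k_i})\cdot\omega\Phi_C,$$
and the right side is computed by Theorem \ref{fmain}.
\end{cor}

\begin{proof}
There are finitely many $\Pi$-orbits of lattices. For a fixed $L$, the set of $j\in\Z^r$ with $1\in\pi^{-j}L$ lies between two translates of $\Z_{\ge0}^r$, and $[\pi^{-j}L:R]=[L:R]+\sum_ik_ij_i$. So the contribution of this orbit to $\prod_i(1-q^{k_i})\,\bZ_C$ tends to $\ch(L/xL)$.
\end{proof}

Pairing the left side with $h_\nu$ gives the orbital integral at $\gamma$ of the indicator function of the parahoric subalgebra $\fp_\nu$, up to the normalization of measures. Hence Corollary \ref{orb} extends the formula of \cite{KTs} to wildly ramified elements.

\end{document}
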